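# All Minimum Cuts in O(min{m log n, m + n log² n}) Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We compute the cactus of all minimum cuts of a weighted undirected graph in $O(\min\{m\log n,\ m+n\log^2 n\})$ time, with high probability. The best previous bound was $O(m\log^3 n)$, due to He, Huang and Saranurak. Our bound is linear when $m=\Omega(n\log^2 n)$. When $m=\omega(n\log n)$, it also improves the best high-probability bound for finding a single minimum cut. The main ingredients are a fast tree packing and a theorem that covers all near-minimum cuts by a constant number of vertex orders.

## 1. Introduction

Let $G=(V,E,w)$ be a connected undirected graph with $n$ vertices, $m$ edges and positive weights. A *cactus* is a connected graph in which each edge lies on at most one cycle. A *cactus representation* of $G$ is a cactus of size $O(n)$, together with a map from $V$ to its nodes. The bipartitions of $V$ obtained by deleting a bridge, or two edges of one cycle, must be exactly the minimum cuts of $G$. Such a representation always exists [DKL76].

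### Previous results

The following bounds hold with high probability on weighted graphs. To our knowledge, [HHS24] is the best previous result for the cactus.

| Output | Time | Source |
|---|---|---|
| Cactus | $O(m\,\mathrm{polylog}\,n)$ | Karger and Panigrahi [KP09] |
| Cactus | $O(m\log^3 n)$ | He, Huang and Saranurak [HHS24] |
| One minimum cut | $O(m\log^3 n)$ | Karger [Kar00] |
| One minimum cut | $O(m\log^2 n)$ | Gawrychowski, Mozes and Weimann [GMW20] |
| One minimum cut | $O(m\log n+n^{1+\varepsilon})$ | [GMW21], building on [MN20] |
| One minimum cut | $O(m\log n)$ | Gholami and Hajiaghayi [GH26] |

The last bound comes from repeating a linear-time algorithm with constant success probability. That algorithm only compares, adds and subtracts weights.

### New results

**Theorem 1.** A cactus representation of $G$ can be computed with high probability by a Monte Carlo algorithm running in time
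$$O\big(\min\{m\log n,\ m+n\log^2 n\}\big).$$

This improves [HHS24] by a factor $\Omega(\log^2 n)$ at every density, and it is optimal for $m=\Omega(n\log^2 n)$. The same bound was previously known for finding one minimum cut of a *simple unweighted* graph [GNT20, GMW20]. We do not improve the deterministic $O(m\,\mathrm{polylog}\,n)$ bound of [HHS24, HLRW24].

The linear dependence on $m$ comes from an algorithmic version of the following structural result.

**Theorem 2.** Every connected weighted graph with minimum cut value $\lambda$ has two circular orders of its vertices such that every cut of value at most $\frac{41}{40}\lambda$ is an arc of one of them. One order does not always suffice.

### Approach and credit

We say that some vertex orders *cover* a family of cuts if each cut is an interval of one of the orders. The proof has three parts.

1. From $p$ orders covering the minimum cuts, we build the cactus in $O(pm)$ time (Section 3).
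2. We find $O(\log n)$ such orders, using a fast tree packing (Sections 4 and 5).
3. Working only in a sparse sample of $G$, we replace these orders by three (Sections 6 and 7).

Sampling followed by tree packing is Karger's framework [Kar00]. Our packing iterates the forest decomposition of Nagamochi and Ibaraki [NI92] and is analysed with a multiplicative-weights potential. The generators of Section 3 are modelled on those for common intervals [BCMR08]. The obstructions in Lemma 10 are the cycles and combs of Benczúr and Goemans [BG08]. Breadth-first layering of overlap graphs goes back to Gyárfás [Gyá85].

Klein, Olver and Yeoh [KOY26] prove a different covering theorem for near-minimum cuts, using a laminar family. The paper [GH26] also uses partial forests and 2-edge cuts, and it has a linear-time routine for 2-respecting cuts. We use no result of these two papers.

## 2. Preliminaries

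We use a RAM with $\Theta(\log n)$-bit words, unit-cost arithmetic on weights (including rounding), and unit-cost random numbers. "With high probability" (w.h.p.) means with probability $1-n^{-c}$ for any prescribed constant $c$. We merge parallel edges of $G$ and assume that $n$ exceeds a suitable constant. Constants are not optimised.

Write $\delta(S)$ for the set of edges leaving $S$, and $d(S)$ for their total weight. Write $\lambda(\cdot)$ for the minimum cut value of a graph. We use the standard inequalities
$$d(A\cap B)+d(A\cup B)\le d(A)+d(B),\qquad d(A\setminus B)+d(B\setminus A)\le d(A)+d(B).\tag{1}$$
If $X\subsetneq V$ is partitioned into nonempty sets $X',X''$, the weight between them is
$$w(X',X'')=\tfrac12\big(d(X')+d(X'')-d(X)\big)\ge\lambda-\tfrac12 d(X).\tag{2}$$

Fix a root $r$ and put $U=V\setminus\{r\}$. A *cut* is a nonempty subset of $U$, and an *order* is a linear order of $U$. A cut is *light* if its value is at most $\frac{41}{40}\lambda$. By (2), a light cut induces a connected subgraph.

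Two sets *overlap* if they intersect and neither contains the other. The *overlap graph* of a family joins its overlapping members. We call the family *connected* if this graph is connected. An order is *admissible* for a family if every member is an interval of it. A family is *orderable* if it has an admissible order.

We use five known results.

**(F1) Sampling [KS96, Kar99].** A graph has $O(n^{2\alpha})$ cuts of value at most $\alpha\lambda$. With the Chernoff bound this gives the following. Suppose each cut $S$ of a random graph has a value that is a sum of independent 0/1 variables with mean $p\,d_{G'}(S)$. If $p\lambda(G')\ge C\ln n$ for a large enough constant $C$, then w.h.p. every cut value is within a factor $1\pm0.01$ of its mean.

**(F2) Sparse certificates [NI92].** In $O(m+n\log n)$ time one can assign each edge to one of its ends, and lay the edges assigned to each vertex end to end from $0$, so that $e$ occupies an interval $I_e$ of length $w_e$ and the following holds. For $c>0$, let $G_c$ have weights $|I_e\cap(0,c]|$. Then $d_{G_c}(S)\ge\min\{d_G(S),c\}$ for all $S$.

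**(F3) Overlap components [FG65].** A family is orderable if and only if each component of its overlap graph is. The *atoms* of a connected family are the classes of elements of its union that belong to the same members. In every admissible order, the union and the atoms are intervals, and the sequence of atoms is the same up to reversal.

**(F4) Tucker's theorem [Tuc72].** A family that is not orderable has members whose traces on some elements $1,2,\dots$ form one of these patterns:

- I. $\{1,2\},\dots,\{p-1,p\},\{p,1\}$, with $p\ge3$.
- II. $\{1,2\},\dots,\{p-2,p-1\},\{1,\dots,p-2,p\},\{2,\dots,p\}$, with $p\ge4$.
- III. $\{1,2\},\dots,\{p-1,p\},\{2,\dots,p-1,p+1\}$, with $p\ge3$.
- IV. $\{1,2\},\{3,4\},\{5,6\},\{2,4,6\}$.
- V. $\{1,2\},\{3,4\},\{1,2,3,4\},\{1,4,5\}$.

**(F5) PQ-trees [BL76, Boo75, McC04].** The admissible orders of an orderable family $\mathcal F$ are the leaf orders of a PQ-tree. A P-node has at least two children, which may be permuted. A Q-node has at least three children, which may be reversed. The tree is unique up to these operations.

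The *sets of the tree* are the leaf sets of its nodes and the unions of consecutive children of Q-nodes. They form the smallest family that contains $\mathcal F$, $U$ and the singletons, and is closed under union, intersection and difference of overlapping members. Given two PQ-trees on $U$ that have a common order, the PQ-tree of their common orders can be computed in $O(n)$ time.

We also use standard data structures. A partition of a line into intervals supports finds in constant amortised time, either under merges only or under splits only [GT85, IA87]. Cartesian trees and constant-time range minimum queries need linear preprocessing [GBT84].

## 3. From orders to the cactus

Fix an order $v_1,\dots,v_{n-1}$ and a threshold $\tau$. For each position, take the longest interval of cut value at most $\tau$ that starts there, and the longest that ends there, when these exist. Call these fewer than $2n$ intervals the *$\tau$-generators*.

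An interval $[i,j]$ of value at most $\tau$ is the intersection of the generator chosen for start $i$ and the generator chosen for end $j$. Hence:

> **(G)** Every interval of value at most $\tau$ is a generator or the intersection of two overlapping generators.

**Lemma 3.** Given a connected graph with $m$ edges and an order, the minimum value of an interval can be found in $O(m)$ time. The $\tau$-generators can be found in $O(m+\nu n)$ time, where $\nu$ is the number of distinct cut values that are at most $\tau$.

*Proof.* Sweep $j=1,\dots,n-1$, implicitly maintaining $f(i)=d(\{v_i,\dots,v_j\})$ for $i\le j$. Step $j$ consists of three operations:

1. Append $f(j)=0$.
2. Add $d(\{v_j\})$ to every entry.
3. For each edge $v_av_j$ with $a<j$, subtract twice its weight from $f(1),\dots,f(a)$.

Call $i$ a *record* if $f(i)<f(i')$ for all $i'<i$. An appended entry is a record, and no operation turns a non-record into a record. We store the list of records, the differences between consecutive record values, and the value of the last record. Operations 1 and 2 take constant time.

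For operation 3, find the last record $i\le a$. If it has no successor, decrease the stored value. Otherwise decrease the difference between $i$ and its successor. While that difference is nonpositive, delete the successor and update the stored numbers. Each index is deleted at most once, and finding $i$ is a query on a line under merges. The sweep therefore takes $O(m)$ time.

After step $j$, the last record has the minimum value. The smallest $i$ with $f(i)\le\tau$, if there is one, is also a record. Record values are distinct, so walking back from the last record finds it in $O(1+\nu)$ steps. A second sweep in the reverse direction gives the remaining generators. ∎

**Lemma 4.** Suppose we are given $p$ orders, and $O(n)$ intervals in each, specified by their endpoints. If all these sets together form an orderable family, its PQ-tree can be computed in $O(pn)$ time.

*Proof.* We replace the intervals of each order by two laminar families.

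Scan the positions from right to left, keeping a stack of disjoint intervals. At position $a$, take the longest given interval starting at $a$, if there is one. Pop the intervals that it meets, and push its union with them. The pushed intervals form a laminar family. The symmetric scan gives a second one.

Each new interval arises from the given ones by unions of intersecting sets. Each given interval $[a,b]$ is the intersection of the interval pushed at $a$ in the first scan and the interval pushed at $b$ in the second. So the replacement preserves the admissible orders.

The PQ-tree of a laminar family is its inclusion tree, with P-nodes only. Intersect the $2p$ trees using (F5). ∎

**Proposition 5.** Given $p$ orders covering the minimum cuts of $G$, a cactus representation can be computed deterministically in $O(pm)$ time.

*Proof.* Use Lemma 3 to find $\lambda=\lambda(G)$ and then the $\lambda$-generators of each order. Here $\nu=1$. The family of all minimum cuts is orderable; this is classical, and it also follows from Lemma 10 below. Thus Lemma 4 gives the PQ-tree of the generators.

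By (1), minimum cuts are closed under union, intersection and difference of overlapping members. Singletons and $U$ overlap nothing. By (G) and (F5), the sets of the tree are therefore exactly the minimum cuts, the singletons and $U$.

Attach a node for $r$ above the root. For each Q-node $x$ with children $y_1,\dots,y_q$, replace its child edges by the cycle $x,y_1,\dots,y_q,x$. The result is a cactus whose bridges and pairs of edges on a cycle represent exactly the sets of the tree.

Every set represented by a cycle is a minimum cut. Indeed, each union of two consecutive children is neither a singleton nor $U$, so it is a minimum cut. These unions generate all runs of children under the three operations.

It remains to contract each bridge that represents a singleton, or $U$, of value greater than $\lambda$. The vertex degrees identify these bridges. ∎

## 4. Packing trees by repeated forest decomposition

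Let $H$ have positive integer weights. We maintain forests $F_1,F_2,\dots$ on its vertex set, initially empty. They are *nested*: vertices connected in $F_{i+1}$ are also connected in $F_i$. Let $h(u,v)$ be the number of forests connecting $u$ and $v$, and put $h(v,v)=\infty$.

To *insert* an edge $e=uv$, add it to every $F_i$ with $h(u,v)<i\le h(u,v)+w_e$. This keeps the forests acyclic and nested. A *pass* inserts every edge once, in any order. The forests are kept from one pass to the next.

**Lemma 6.** Let $k=\lambda(H)\ge1$ and $L>4000\ln(20nk)$. After $L$ passes, $F_i$ is a spanning tree for every $i\le0.46Lk$. Each edge $e$ lies in at most $Lw_e$ forests.

*Proof.* The second claim is immediate. Let $a_i^t$ be the number of components of $F_i$ after pass $t$, minus one.

The edges between these components have total weight at least $ka_i^t/2$. During pass $t$, each such edge $e$ was added to $w_e$ forests. All of them have index less than $i$, since otherwise the ends of $e$ would be connected in $F_i$. Each addition removes one component, so
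$$\sum_{j\le i}\big(a_j^{t-1}-a_j^t\big)\ge\frac k2\,a_i^t .$$

Put $\varepsilon=1/40$, $z=1-2\varepsilon/k$ and $\Psi_t=\sum_{i\ge1}z^ia_i^t$. Multiplying the inequality by $z^i$ and summing over $i$ gives
$$\Psi_{t-1}-\Psi_t\ge(1-z)\frac k2\,\Psi_t=\varepsilon\Psi_t .$$
Since $\Psi_0\le20nk$ and $\ln(1+\varepsilon)\ge0.98\varepsilon$, we obtain $\Psi_L\le20nk\,e^{-0.98\varepsilon L}$.

For $i\le0.46Lk$ we have $z^{-i}\le\exp\big(2\varepsilon i/(k-2\varepsilon)\big)\le e^{0.97\varepsilon L}$. Therefore
$$a_i^L\le z^{-i}\Psi_L\le20nk\,e^{-L/4000}<1.\qquad∎$$

Discarding all forests after $F_N$ does not affect the first $N$. We call $N$ the *cap*.

**Lemma 7.** Let the cap be $N=\log^{O(1)}n$. On a multigraph with $n'\le n$ vertices and $m'$ edges, each pass can be performed in $O(m'+n'+N)$ time, in an edge order chosen by the algorithm. The pass reports the range of forests that receives each edge.

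*Proof.* Between passes we store a list $x_1,\dots,x_{n'}$ of the vertices and numbers $b_i$ such that
$$h(x_i,x_j)=\min\{b_i,\dots,b_{j-1}\}\qquad(i<j).\tag{3}$$
Initially all $b_i$ are $0$. Let $h_0$ denote $h$ at the start of the pass.

*The edge order.* Maintain a set $X$ of scanned vertices, and put $\rho(v)=\max_{x\in X}h(x,v)$. Initially $X$ is empty and $\rho=0$. Repeatedly choose $u\notin X$ with maximum $\rho(u)$, add it to $X$, and insert all edges $uv$ with $v\notin X$.

While $u$ is the most recently scanned vertex, we have
$$h(u,v)=\rho(v)\quad\text{for all }v\notin X.\tag{4}$$
This is clear when the first vertex is scanned. Inserting an edge at $u$ preserves (4), because it only enlarges components containing $u$. When the next vertex $u'$ is chosen, every other unscanned $v$ satisfies
$$h(u',v)\ge\min\{h(u',u),h(u,v)\}=\min\{\rho(u'),\rho(v)\}=\rho(v).$$
So (4) holds for $u'$ too. Thus $\rho$ determines the range of forests for each insertion.

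*How $\rho$ changes.* Define $\mathrm{Raise}(v,y)$ to be the update
$$\rho(s)\leftarrow\max\big\{\rho(s),\ \min\{y,h_0(v,s)\}\big\}\quad\text{for all vertices }s.$$
Every edge inserted so far in this pass has an end in $X$. So a component of $F_i$ that avoids $X$ is unchanged since the start of the pass. It follows that scanning $u$ performs $\mathrm{Raise}(u,\infty)$, and inserting $e=uv$ performs $\mathrm{Raise}(v,\min\{N,\rho(v)+w_e\})$.

*Implementing Raise.* Build the Cartesian tree of the $b_i$. Its root is the whole vertex list. A block $B$ with at least two vertices is split into two children at a smallest $b_i$ inside it; call this number $\beta(B)$. Singletons have $\beta=\infty$. By (3), $h_0(v,s)$ is the $\beta$-value of the smallest block containing $v$ and $s$.

We maintain a partition of the list into blocks, initially just the root. On each block $B$, the function $\rho$ is constant and satisfies
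$$\beta(\mathrm{parent}(B))\le\rho(B)\le\beta(B),$$
where the lower bound is read as $0$ for the root.

To perform $\mathrm{Raise}(v,y)$, where $y\ge\rho(v)$, find the block $B$ containing $v$. While $\beta(B)<y$, replace $B$ by its two children, give both the value $\beta(B)$, and continue with the child containing $v$. Give the final block the value $y$. This is the correct update inside the original block, and it preserves the invariant. A vertex $s$ in another block $B'$ needs no update, since $h_0(v,s)\le\beta(\mathrm{parent}(B'))\le\rho(s)$.

There are fewer than $n'$ splits in a pass, and finding a block is a query on a line under splits. Scanned vertices are singleton blocks. We keep the other blocks in buckets indexed by $\rho\in\{0,\dots,N\}$. A constant-depth tree of $\lfloor\frac12\log n\rfloor$-bit masks maintains the largest nonempty bucket in constant time, using a lookup table built once.

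*The new list.* Use the scan order $u_1,\dots,u_{n'}$, and let $b_i$ be the value of $\rho(u_{i+1})$ when $u_{i+1}$ is chosen. By (4), $h(u_i,u_{i+1})\ge b_i$. At that moment, no forest of index greater than $b_i$ connects $\{u_1,\dots,u_i\}$ to its complement. Later insertions in the pass lie inside the complement. These two facts give (3) at the end of the pass. ∎

## 5. Finding O(log n) orders

Put $\mu=\min\{m,n\log n\}$. Let $M=\Theta(\log n)$ be a multiple of $8$, with a sufficiently large implied constant. The next lemma constructs Karger's skeleton. We include a proof because we need this particular running time.

**Lemma 8.** In $O(m+\mu\log n)$ time one can construct a graph $H$ on $V$ with $O(\mu)$ edges and integer weights at most $M$. W.h.p., $M/33\le\lambda(H)\le1.01M$ and every minimum cut of $G$ is light in $H$.

*Proof.* Let $\lambda=\lambda(G)$, and compute the intervals of (F2).

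*Sampling at scale $c$.* For each vertex, divide $(0,c]$ into $M$ equal cells and choose an independent uniform point in each cell. In the graph $H_c$, the weight of $e$ is the number of points of its assigned vertex that lie in $I_e$. Edges of weight zero are omitted, so $H_c$ has at most $\min\{m,nM\}=O(\mu)$ edges. Each $d_{H_c}(S)$ is a sum of independent 0/1 variables with mean $(M/c)\,d_{G_c}(S)$. By (F1), (F2) and the Chernoff bound, w.h.p.
$$c\le\lambda\ \Rightarrow\ \lambda(H_c)\ge M/2,\qquad c\ge16\lambda\ \Rightarrow\ \lambda(H_c)<M/8.\tag{5}$$

If $m\le n\log n$, we build $H_c$ in $O(m)$ time. Whole cells are counted arithmetically, and points are generated only in cells that contain an interval endpoint. Otherwise we locate all $nM$ points by binary search. By concavity, this takes $O\big(M\sum_v\log(2+\deg v)\big)=O(\mu\log(m/n))$ time.

*Testing a scale.* We use Matula's method [Mat93] on $H_c$, with $q=M/8$. Repeat these steps:

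1. If only one vertex remains, answer "high".
2. If some vertex has weighted degree less than $4q$, answer "low".
3. Run one pass from empty forests with cap $q$. Contract the components of $F_q$ and delete loops.

The answer "low" implies $\lambda(H_c)<M/2$. Vertices that are merged are connected in all $q$ forests, so no cut of value less than $q$ separates them. Hence "high" implies $\lambda(H_c)\ge M/8$. By (5), "low" implies $c>\lambda$ and "high" implies $c<16\lambda$.

Consider a pass on $n'$ vertices. Each surviving edge $e$ lies in $w_e$ of the forests, so the surviving weight is at most $qn'$. If another pass follows, all its degrees are at least $4q$, so it has at most $n'/2$ vertices. Thus round $i$ has $O(\min\{\mu,qn/2^i\})$ edges, and the whole test takes $O(\mu\log\log n)$ time.

*Choosing the scale.* Compute a maximum spanning tree of $G$ in $O(m+n\log n)$ time, and let $b$ be its smallest weight. Then $b\le\lambda\le mb$. Binary search among the scales $2^ib$, keeping a lower scale that is less than $16\lambda$ and an upper scale that is greater than $\lambda$. After $O(\log\log n)$ tests the two scales are consecutive, and the upper one satisfies $\lambda<c<32\lambda$.

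Let $H$ be a fresh sample $H_c$. By (F2), $\lambda(G_c)=\lambda$, and every minimum cut of $G$ is a minimum cut of $G_c$. The claims about $H$ follow from (F1), since $1.01/0.99<41/40$.

If $m\le n\log^3n$, all samples and tests together take $O(\mu(\log\log n)^2)$ time. Otherwise they take $O(n\log^2n\log\log n)=O(m)$ time. ∎

From now on we condition on the success of Lemma 8, and put $k=\lambda(H)$.

**Proposition 9.** In $O(\mu\log n)$ time one can compute $K=O(\log n)$ orders that w.h.p. cover all light cuts of $H$.

*Proof.* *Trees.* Let $L=O(\log n)$ be a multiple of $100$ that exceeds $4000\ln(40nM)$. Run $L$ passes on $H$ with cap $LM$. Let $N^*$ be the number of resulting spanning trees; it equals $\min_i b_i$ in (3). By Lemma 6, $N^*\ge0.46Lk$.

Choose $K$ independent uniform indices in $\{1,\dots,N^*\}$. Sort them, and tabulate how many are at most each possible index. The reported insertion ranges then give the $K$ chosen trees in $O(\mu L+Kn)$ time.

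Fix a light cut $S$. A chosen tree $T$ has at least one edge in $\delta(S)$, and the expected number is at most $L\,d_H(S)/N^*\le5/2$. So with probability at least $1/4$, it has at most two.

*Extra edges.* For each chosen tree $T$, draw a fresh set $R$ that contains each edge $e$ of $H$ independently with probability $1-(1-1/M)^{w_e}$. Put $J=T\cup R$. We claim that the following event has probability $\Omega(1)$:

> $(*)$ At most two edges of $J$ leave $S$, and both $S$ and $V\setminus S$ induce connected subgraphs of $J$.

Since $d_H(S)\le2M$, the set $R$ misses $\delta(S)$ with probability at least $1/16$. This suffices if $T$ has one edge in $\delta(S)$.

If $T$ has two such edges, then one side of the cut is connected in $T$, and the other has two components $X',X''$. By (2), $w(X',X'')\ge k/3\ge M/99$. Hence $R$ contains an edge between them with probability at least $1-e^{-1/99}$, independently of whether it misses $\delta(S)$. This proves the claim.

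*The order.* Take a depth-first search tree of $J$ rooted at $r$, and write $D_x$ for the subtree of $x$. Let $\mathrm{low}(x)$ be the least depth reached by a non-tree edge with an end in $D_x$, or $\infty$ if there is none. Reorder the children of every vertex so that one with the smallest low value is last. Output the preorder, omitting $r$. This takes $O(\mu)$ time.

Assume $(*)$. If just one edge of the search tree leaves $S$, then $S$ is a subtree, and hence an interval. Otherwise two tree edges leave $S$, and no other edge does. The set $S$ cannot be a union of two disjoint subtrees, because it is connected and the search tree has no cross edges. Thus $S=D_u\setminus D_v$ for some proper descendant $v$ of $u$.

Since $V\setminus S$ is connected, a non-tree edge joins $D_v$ to a proper ancestor of $u$. No non-tree edge joins $S$ to such an ancestor. Therefore the tree path from $u$ to $v$ always takes the last child. So $D_v$ is a suffix of $D_u$ in the preorder, and $S$ is an interval.

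Each light cut is thus an interval of each order with probability $\Omega(1)$, independently across the orders. There are $O(n^3)$ light cuts by (F1), so $K=O(\log n)$ orders suffice. ∎

Lemma 8 and Propositions 9 and 5 already give the $O(m\log n)$ bound.

## 6. The structure of light cuts

In this section $H$ may be any connected weighted graph, with $k=\lambda(H)$. For $\emptyset\ne S\subsetneq V$, define the *excess* $x(S)=d(S)/k-1\ge0$.

**Lemma 10.** A family of light cuts with total excess less than $1$ is orderable. In particular, any family of at most $39$ light cuts is orderable, and so is the family of all minimum cuts.

*Proof.* Suppose not, and apply (F4). We may replace a set by its complement in $V$, since this preserves its excess.

*Patterns I–III.* Each of these gives sets $C_1,\dots,C_p$ with traces as in pattern I, together with a vertex $z$ that lies in none of them:

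- In I, take $z=r$.
- In II, complement the last two sets, use the cycle $1,\dots,p-1,r$, and take $z=p$.
- In III, complement the last set and take $z=p+1$.

Put $A=C_1\cup\dots\cup C_{p-2}$, $B=C_{p-1}$ and $C=C_p$. Repeated use of (1) gives $x(A)\le\sum_{i\le p-2}x(C_i)$. The four sets
$$(A\cap B)\setminus C,\qquad(B\cap C)\setminus A,\qquad(A\cap C)\setminus B,\qquad V\setminus(A\cup B\cup C)$$
are nonempty and disjoint. An edge joining two of them is cut by two of $A,B,C$. Any other edge leaving one of them is cut by at least one of $A,B,C$. Hence $4k\le d(A)+d(B)+d(C)$. This gives $\sum_ix(C_i)\ge1$, a contradiction.

*Patterns IV and V.* In V, complement the third set, so that its trace becomes $\{5,r\}$. Both patterns now give sets $T_1,T_2,T_3$ whose traces are disjoint pairs, and a light cut $S$ that splits each pair.

The sets $T_1\setminus(T_2\cup T_3)$, $T_2\setminus T_3$ and $T_3$ are disjoint, and $S$ splits each of them. By (1), their total excess is at most $6/40$. Applying (2) to each gives
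$$d(S)\ge\tfrac12\big(3-\tfrac6{40}\big)k>\tfrac{41}{40}k,$$
a contradiction. ∎

Let $\mathcal Y$ be any list of light cuts, with repetitions allowed, and let $\Gamma$ be its overlap graph. All distances below are measured in $\Gamma$.

**Lemma 11.** For every $Y_0\in\mathcal Y$, the sets within distance $16$ of $Y_0$ form an orderable family.

*Proof.* We may assume that $Y_0$ has a neighbour $Y_1$. For each $Y$ within distance $16$, let $\mathcal P_Y$ consist of $Y_1$ and the sets on a shortest path from $Y_0$ to $Y$. Call an order *good for $Y$* if it is admissible for $\mathcal P_Y$ and places $Y_0\setminus Y_1$ before $Y_1$.

In a good order, call the left boundary of $Y_0$ the *origin*. For each of the two boundaries of $Y$, take the set of elements between that boundary and the origin. Call it a *left set* or a *right set*, according to its side of the origin. The empty set counts as both. By (F3), these two sets and their sides do not depend on which good order is used.

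For any $Y$ and $Y'$, the family $\mathcal P_Y\cup\mathcal P_{Y'}$ has at most $34$ members. By Lemma 10, after a reversal if needed, some order is good for both. Hence any two left sets are nested, any two right sets are nested, and every left set is disjoint from every right set.

We can therefore order $U$ so that all left sets are intervals ending at one boundary, and all right sets are intervals starting at that boundary. Each $Y$ is a difference of two left sets, a difference of two right sets, or the union of a left set and a right set. So each $Y$ is an interval of this order. ∎

In each component of $\Gamma$, choose a set of largest cardinality as the root, and fix a breadth-first search tree. The *level* $\ell(Y)$ is the distance from $Y$ to its root.

**Theorem 12.** Let $I$ be a set of integers that contains no three consecutive ones. Then $\{Y\in\mathcal Y:\ell(Y)\in I\}$ is orderable.

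*Proof.* We use an elementary observation.

> **(N)** If $Y\subseteq Z$, and $Y'$ overlaps $Y$ but does not overlap $Z$, then $Y'\subsetneq Z$.

Indeed, $Y'$ meets $Z$ and cannot contain $Z$.

By (F3) we may work in one component of $\Gamma$. Suppose $Y\subseteq Z$ lie in this component and $\ell(Y)\ge1$. Then some proper ancestor of $Y$ overlaps $Z$. Otherwise, repeated use of (N) would make the root a proper subset of $Z$. This has three consequences.

**(a)** *If $Y\subseteq Z$ and $\ell(Y)\ge1$, then $\ell(Z)\le\ell(Y)$.* This is immediate.

**(b)** *Two intersecting sets of the same positive level are within distance $2$.* If they do not overlap, they are nested. The ancestor found above must then be the parent of the smaller set, because adjacent sets differ in level by at most one.

**(c)** *Let $\mathcal C$ be a connected subfamily with all levels at least $i$, where $i\ge3$, and let $W=\bigcup\mathcal C$. Then no set $P$ of level $i-1$ is contained in $W$.*

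To prove (c), let $Q$ be the parent of $P$. It has level $i-2$, so it overlaps no member of $\mathcal C$. By (a), it is contained in no member of $\mathcal C$. So each member is contained in $Q$ or disjoint from $Q$. Since $\mathcal C$ is connected, the same holds for $W$. But $P$ overlaps $Q$, so $P\not\subseteq W$.

Now let $\mathcal C$ be an overlap component of the family in the theorem. Its levels lie in $\{i,i+1\}$ for some $i$. By (F3), it suffices to show that $\mathcal C$ is orderable. If $i\le2$, apply Lemma 11 at the root. Otherwise fix $Y_0\in\mathcal C$. We show that all of $\mathcal C$ lies within distance $13$ of $Y_0$, so that Lemma 11 applies again.

Suppose not. Take a path in $\mathcal C$ from $Y_0$ that ends at its first set at distance $14$ from $Y_0$. Add the parents of its sets of level $i+1$, obtaining a connected family $\mathcal C'$. Let $\mathcal E$ consist of the parents of the sets of level $i$ in $\mathcal C'$. All of $\mathcal C'\cup\mathcal E$ lies within distance $16$ of $Y_0$, so it has an admissible order.

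In this order, $W=\bigcup\mathcal C'$ is an interval. Each member of $\mathcal E$ meets $W$, and by (c) it is not contained in $W$. It therefore contains the first or the last element of $W$. By (b), this divides $\mathcal E$ into two classes, each of diameter at most $2$.

Every set on the path is within distance $2$ of $\mathcal E$. So the sets on the path fall into two classes, each of diameter at most $6$. If both classes occur, an edge of the path joins them. Thus the ends of the path are within distance $6+1+6=13$, a contradiction. ∎

*Proof of Theorem 2.* Let $\mathcal Y$ consist of all light cuts. Apply Theorem 12 to the even levels and to the odd levels. Close each of the two orders into a circle through $r$.

For the last claim, take a wheel with $80$ rim vertices, rim weights $1/2$ and spoke weights $1/80$. Its minimum cut value is $1$, and every pair of adjacent rim vertices has cut value $41/40$. No circular order that includes the hub makes all these pairs consecutive. ∎

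## 7. Computing three orders

We return to the graph $H$ of Lemma 8 and the $K$ orders of Proposition 9. The overlap graph may have quadratically many edges, so we search it implicitly.

**Lemma 13.** Let $\mathcal Y$ consist of $O(n)$ light intervals from each of the $K$ orders. The levels of Section 6 can be computed in $O(n\log^2n)$ time.

*Proof.* Run breadth-first search. Whenever the queue is empty, choose a largest undiscovered set as a new root. To process a set $Y$, *mark* all edges of $\delta_H(Y)$. Then discover every undiscovered set that contains both ends of a marked edge.

*Correctness.* We show by induction that this discovers exactly the undiscovered neighbours of $Y$. If $Z$ overlaps $Y$, then $Z$ contains an edge of $\delta_H(Y)$, because $H[Z]$ is connected.

Conversely, let $Z$ be discovered at this step. It contains a newly marked edge, so it overlaps $Y$ or properly contains $Y$. By induction, it overlaps no proper ancestor of $Y$. If $Y\subsetneq Z$, then (N) shows that the current root is a proper subset of $Z$. This contradicts the choice of the root.

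*Listing $\delta_H(Y)$.* For each order, bucket-sort both orientations of all edges by the position of the tail. Prepare range minimum and maximum queries on the positions of the heads. This takes $O(\mu K)$ time in total.

In the order to which $Y$ belongs, the arcs with tail in $Y$ form a subarray. Recursive range queries report those whose head lies to the left or right of $Y$, in constant time per arc. There are at most $d_H(Y)=O(\log n)$ of them. The total over all $Y$ is $O(nK\log n)$.

*Maintaining colours.* We colour the vertices so that an edge of $H$ is marked exactly when its ends have different colours. Initially there is one colour. The *volume* of a vertex set is the total length of its adjacency lists.

When processing $Y$, group the unmarked edges of $\delta_H(Y)$ by the colour of their ends. Handle each group $D$ as follows. Mark $D$. Let $A$ be the set reachable along unmarked edges from the ends of $D$ inside $Y$. Define $B$ in the same way from the ends outside $Y$. These are disjoint subsets of one colour class.

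As in [ES81], explore $A$ and $B$ alternately, one adjacency entry at a time. Give a new colour to the set that is finished first. No unmarked edge leaves this set, and every edge of $D$ does. Edges marked earlier still have ends of different colours. So the invariant is restored.

The time spent is proportional to the volume of the recoloured set, which is at most half the volume of its old class. Each vertex is therefore recoloured $O(\log n)$ times, and all explorations take $O(\mu\log n)$ time.

*Discovering sets.* Since $H[Z]$ is connected, a set $Z\in\mathcal Y$ contains a marked edge if and only if it has more than one colour. Equivalently, it contains two differently coloured vertices that are consecutive in its own order.

After each recolouring, compare every recoloured vertex with its at most $2K$ neighbours in the orders. This costs $O(nK\log n)$ in total. Colour classes only split, so each of the fewer than $nK$ consecutive pairs becomes differently coloured at most once.

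When this happens, report and delete the undiscovered intervals of that order that contain the pair. For this we keep the intervals in a balanced tree sorted by left endpoint, storing the largest right endpoint in each subtree. The cost is $O(\log n)$ per query and per deleted interval, hence $O(nK\log n)$ in total.

Since $K=O(\log n)$ and $\mu\le n\log n$, every term is $O(n\log^2n)$. ∎

*Proof of Theorem 1.* Compute $H$ and the $K$ orders in $O(m+\mu\log n)$ time, using Lemma 8 and Proposition 9. W.h.p., every minimum cut of $G$ is light in $H$, and the orders cover all light cuts of $H$. Assume that this holds. The rest of the algorithm is deterministic, and we abort any run that exceeds the time bound.

If $m\le n\log n$, apply Proposition 5 to the $K$ orders. The total time is $O(m\log n)$.

Otherwise, perform the following steps.

1. Apply Lemma 3 to $H$ and each order. This first gives $k$, and then the list $\mathcal Y$ of all $\frac{41}{40}k$-generators. Cut values in $H$ are integers, so $\nu=O(\log n)$. The time is $O(n\log^2n)$.
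2. Compute the levels of $\mathcal Y$ by Lemma 13, in $O(n\log^2n)$ time.
3. For $c=0,1,2$, let $\mathcal Y_c=\{Y\in\mathcal Y:\ell(Y)\not\equiv c\pmod 3\}$. This family is orderable by Theorem 12. Lemma 4 gives an admissible order $\pi_c$ in $O(n\log n)$ time.
4. Apply Proposition 5 to $G$ and the orders $\pi_0,\pi_1,\pi_2$, in $O(m)$ time.

To justify step 4, let $S$ be a minimum cut of $G$. By (G), it is a member of $\mathcal Y$ or the intersection of two overlapping members. These sets occupy at most two residues of levels modulo $3$, so they lie in a common $\mathcal Y_c$. Thus $S$ is an interval of $\pi_c$.

The total time in this case is $O(m+n\log^2n)$. In both cases, the time is within a constant factor of the minimum of the two bounds. ∎
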